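\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sU}{\mathsf U}
\newcommand{\sa}{\mathsf a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}

\title{\bf Formation of unstable shocks for compressible Euler\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
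For all integers $d,n\ge1$ we construct smooth solutions of the compressible Euler equations on $\R^d$ whose first singularity is an asymptotically self-similar $C^{\frac1{2n+1}}$ cusp at a single point. No symmetry is imposed, and vorticity and entropy are allowed. Near each of these solutions, the initial data that produce a cusp with the same exponent form a submanifold of codimension exactly $(n-1)(d+1)$. The proof applies to the fastest wave of a general symmetrizable hyperbolic system. It rests on a weighted energy estimate for Alinhac's good unknown, which shows that in characteristic coordinates the solution is regular, and differentiable in the data, up to the time of the shock.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setup of compressible Euler}

We consider the Euler equations on $\R^d$, $d\ge1$, written for the pressure $p$, the velocity $v$ and the specific entropy $\eta$:
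\begin{equation}\label{eq:Euler}
\p_tp+v\cdot\nabla p+\rho c_{\rm s}^2\operatorname{div}v=0,\qquad
\rho(\p_tv+v\cdot\nabla v)+\nabla p=0,\qquad
\p_t\eta+v\cdot\nabla\eta=0 .
\end{equation}
The density $\rho$ is determined by a smooth equation of state $p=p(\rho,\eta)$ with $c_{\rm s}^2=\p_\rho p>0$. The data are Sobolev perturbations of a constant state at which $\rho>0$ and $\p_\rho(\rho c_{\rm s})\neq0$. Every ideal gas with adiabatic exponent $\gamma>1$ is included. We write $x=(x_1,y)$ with $y\in\R^{d-1}$.

\subsection{Brief historical overview}

Constructive proofs of shock formation in several dimensions begin with Alinhac \cite{Al95,Al99} and Christodoulou \cite{Ch07}. Luk and Speck \cite{LS18,LS24} treated Euler flows with vorticity and entropy near simple plane waves. Buckmaster, Shkoller and Vicol identified the stable self-similar profile and the resulting $C^{\frac13}$ cusp, first in azimuthal symmetry \cite{BSV1} and then in three dimensions \cite{BSV2,BSV3}. Portions of the boundary of the maximal development were constructed by Shkoller and Vicol \cite{SV} and by Abbrescia and Speck \cite{AS1,AS2}. For other systems with several speeds, see \cite{Sp19} and, in one dimension, \cite{ACG}.

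Much less is known about unstable shocks. Buckmaster and Iyer \cite{BI} constructed $C^{\frac15}$ cusps for 2D isentropic Euler in azimuthal symmetry, and proved that they are stable in $C^8$ up to codimension two. Neal, Shkoller and Vicol \cite{NSV} obtained $C^{\frac1{2n+1}}$ cusps for every $n$ for the non-isentropic equations in one dimension, with codimension $2n-2$ in $W^{2n+2,\infty}$. There are related results for scalar models \cite{CGM,OP}. In both \cite{BI} and \cite{NSV}, the solutions and their perturbations are governed by a system in one space variable. To our knowledge, the stability problem for these cusps has not previously been solved for the Euler equations outside of symmetry, for any $n\ge2$.

\subsection{Unstable shocks for the Burgers equation}\label{s:Burgers}

The codimension can be predicted from $\p_tw+w\p_{x_1}w=0$ on $\R^d$ with data $g$. The characteristics are $x_1=u+tg(u,y)$, with Jacobian $\mu=1+t\p_ug$. Suppose that $\mu$ first vanishes at $(t,u,y)=(1,0,0)$. The cusp has exponent $\frac1{2n+1}$ when $\mu(1,u,0)$ vanishes to order $2n$. Since $\mu(1,\cdot)\ge0$, we have $|\nabla_y\mu|\lesssim\mu^{1/2}$, so $\nabla_y\mu(1,u,0)$ must also vanish to order $n$. This makes $2n+n(d-1)$ conditions. The time and place of the shock supply $d+1$ free parameters, and $(n-1)(d+1)$ conditions remain.

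The corresponding profiles are explicit (cf.\ \cite{EF,CGM}). Let $\cP(\omega,Y)$ be a positive definite quadratic form in $(\omega^n,Y)\in\R\times\R^{d-1}$, and define $W=W_\cP(X,Y)$ by
\begin{equation}\label{eq:profile}
X=-W-\int_0^W\cP(\omega,Y)\,d\omega .
\end{equation}
This function solves the self-similar Burgers equation
\[
-\tfrac1{2n}W+\big(\tfrac{2n+1}{2n}X+W\big)\p_XW+\tfrac12Y\cdot\nabla_YW=0 .
\]
For $d=1$, $n=2$ and $\cP=5\omega^4$ it is the profile $X=-W-W^5$ of \cite{BI}.

\subsection{Rough statement of main theorem}

\begin{theorem}\label{thm:rough}
For all $d,n\ge1$ there are smooth, compactly supported perturbations of the constant state for which the solution of \eqref{eq:Euler} first becomes singular at a single point. The singularity is a $C^{\frac1{2n+1}}$ cusp, asymptotically self-similar with a profile \eqref{eq:profile}. The vorticity and the entropy gradient remain bounded.

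In a Sobolev neighborhood of such data, the data that produce a cusp with exponent $\frac1{2n+1}$ form a $C^{1,1}$ submanifold of codimension $(n-1)(d+1)$. All other data in the neighborhood produce a cusp with exponent $\frac1{2m+1}$ for some $1\le m<n$.
\end{theorem}

Thus the $C^{\frac15}$ shock, which has codimension two in azimuthal symmetry, has codimension three in the plane and four in space.

\section{Statement of main theorem}

\subsection{Characteristic coordinates}

We work with a general system
\begin{equation}\label{eq:sys}
\p_t\sU+\sum_{j=1}^dA_j(\sU)\p_{x_j}\sU=G(\sU),\qquad \sU(0)=\sU_0 .
\end{equation}
The coefficients are smooth on an open set containing $0$, and $G(0)=0$. We assume that there is a smooth symmetric matrix $S(U)>0$ such that each $SA_j$ is symmetric. For $q=(q_2,\dots,q_d)$ put $A(U,q)=A_1-\sum_{j\ge2}q_jA_j$. We assume that \emph{the largest eigenvalue $\lambda(U,q)$ of $A(U,q)$ is simple} on an open set $\cW\ni(0,0)$, with a smooth eigenvector $r$. We normalize $Sr\cdot r=1$, so that $\ell=(Sr)^T$ is a left eigenvector with $\ell r=1$. After a translation $x_1\mapsto x_1-\lambda(0,0)t$ we have $\lambda(0,0)=0$. All data are assumed to satisfy $(\sU_0(x),0)\in\cW$ for every $x$.

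For \eqref{eq:Euler}, $\sU$ is the deviation of $(p,v,\eta)$ from the constant state and $S=\operatorname{diag}((\rho c_{\rm s}^2)^{-1},\rho I,1)$. With $\nu=(1,-q)$, and before the translation,
\begin{equation}\label{eq:Euler:r}
\lambda=v\cdot\nu+c_{\rm s}|\nu|,\qquad r\parallel(\rho c_{\rm s},\nu/|\nu|,0).
\end{equation}
Here $\lambda_Ur\ne0$ exactly when $\p_\rho(\rho c_{\rm s})\neq0$.

The characteristic surfaces $x_1=\varphi(t,u,y)$, and the solution in the coordinates $(t,u,y)$, are defined by
\begin{equation}\label{eq:eik}
U(t,u,y)=\sU(t,\varphi(t,u,y),y),\qquad \p_t\varphi=\lambda(U,\nabla_y\varphi),\qquad\varphi(0,u,y)=u .
\end{equation}
Set $\mu=\p_u\varphi$ and $\Psi=(U,\varphi-u)$. Let $T_*$ be the maximal time for which these objects exist with $\mu>0$ and $(U,\nabla_y\varphi)\in\cW$ (see Lemma \ref{l:local}). We write $k_N=\lfloor N/2\rfloor+1$.

\begin{definition}
Data $\sU_0\in H^{d+7}(\R^d)$ form a \emph{regular shock} if $T_*<\infty$ and the following hold.
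\begin{enumerate}
\item The derivatives of $\Psi$ of order at most $k_{d+7}$ extend continuously to $[0,T_*]\times\R^d$ and tend to zero at infinity, and $(U,\nabla_y\varphi)$ stays in a compact subset of $\cW$.
\item The function $\mu(T_*,\cdot)$ has zeros, called \emph{singular points}, and $\p_t\mu<0$ at each of them.
\end{enumerate}
Its \emph{cusp exponent} is the supremum of those $\beta$ for which $\sU(t)$ is bounded in $C^\beta(\R^d)$ on $[0,T_*)$.

A singular point $\xi_*=(T_*,u_*,y_*)$ has \emph{order $n$} if $\p_u^j\mu(\xi_*)=0$ for $j<2n$ and $\p_u^{2n}\mu(\xi_*)\ne0$. The shock has \emph{type $n$} if there is only one singular point, this point has order $n$, and
\begin{equation}\label{eq:P}
P(\zeta,Y)=\frac{\p_u^{2n}\mu(\xi_*)}{(2n)!}\zeta^{2n}+\frac{\p_u^n\nabla_y\mu(\xi_*)}{n!}\cdot\zeta^nY+\frac12\nabla_y^2\mu(\xi_*)Y\cdot Y
\end{equation}
is positive definite as a quadratic form in $(\zeta^n,Y)$.
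\end{definition}

\subsection{Initial data assumptions}\label{s:data}

For the existence statement we assume $\lambda_Ur\ne0$ at $(0,0)$. Let $\Gamma$ be the simple wave curve, defined on its maximal interval $I$ by
\[
\Gamma(0)=0,\qquad \Gamma'=\frac{r}{\lambda_Ur}(\Gamma,0).
\]
Then $\lambda(\Gamma(\sigma),0)=\sigma$. Fix $g\in C_c^\infty(\R^d;I)$ such that $1+\p_ug$ is nonnegative and vanishes only at the origin, where it has order $n$ and the form \eqref{eq:P} is positive definite. The amplitude of $g$ need not be small. An example is $g=g_1(u)g_2(y)$, where $g_1'=-1+u^{2n}$ and $g_2=1-|y|^2$ near the origin, while $g_1'>-1$ and $0\le g_2<1$ away from it.

Fix a cut-off $\chi_0\in C_c^\infty(\R^d)$ equal to $1$ near the origin. For $\sa=((\sa_j),(\sa_j'))\in\R^{(n-1)(d+1)}$ put
\[
g_\sa(u,y)=\chi_0(u,y)\Big(\sum_{j=2}^{2n-1}\sa_ju^j+\sum_{j=2}^{n}u^j\,\sa_j'\cdot y\Big).
\]
Our data, with a free perturbation $\widehat U$, are
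\begin{equation}\label{eq:data}
\sU_0(x_1,y)=\big(\Gamma(g+g_\sa)+\widehat U\big)(x_1/\eps,y).
\end{equation}

\subsection{Main theorem}

Let $N_0=\max\{d+7,\ 2n+\lfloor\frac{d+7}2\rfloor\}$.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and let $N\ge N_0$ be an integer.

\emph{(i) Existence.} Under the assumptions of Section \ref{s:data} there is $\eps_0>0$ with the following property. If $0<\eps\le\eps_0$ and $\|\widehat U\|_{H^N}\le\eps_0$, then $\sa$ can be chosen so that the data \eqref{eq:data} form a shock of type $n$. As $\eps+\|\widehat U\|_{H^N}\to0$, we have $\sa\to0$ and $T_*/\eps\to1$.

\emph{(ii) Profile.} A shock of type $n$ arising from $H^N$ data has cusp exponent $\frac1{2n+1}$, and this exponent is attained. As $\tau=T_*-t\to0$, the norm $\|\nabla_x\sU(t)\|_{L^\infty}$ is comparable to $\tau^{-1}$, and
\begin{equation}\label{eq:grad}
\nabla_x\sU=\mu^{-1}(\ell\,\p_uU)\,r\otimes(1,-\nabla_y\varphi)+O(1).
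\end{equation}
Put $\kappa=-\p_t\mu(\xi_*)$, $r_*=(r/\lambda_Ur)(\xi_*)$ and $\cP(\omega,Y)=\kappa^{-1}P(-\omega/\kappa,Y)$. Then, with $y=y_*+\tau^{\frac12}Y$ and $x_1=\varphi(t,u_*,y)$,
\begin{equation}\label{eq:limit}
\lim_{t\to T_*}\tau^{-\frac1{2n}}\Big(\sU\big(t,x_1+\tau^{\frac{2n+1}{2n}}X,y\big)-\sU(t,x_1,y)\Big)=W_\cP(X,Y)\,r_*
\end{equation}
locally uniformly in $(X,Y)$.

\emph{(iii) Codimension.} Let $\bar\sU_0\in H^\infty$ be any data that form a shock of type $n$. There are a neighborhood $\mathcal O$ of $\bar\sU_0$ in $H^N$ and a $C^{1,1}$ submanifold $\mathcal M\subset\mathcal O$ of codimension $(n-1)(d+1)$, containing $\bar\sU_0$, such that:
\begin{itemize}
\item all data in $\mathcal M$ form a shock of type $n$;
\item all data in $\mathcal O\setminus\mathcal M$ form a regular shock with cusp exponent $\frac1{2m+1}$ for some $1\le m<n$.
\end{itemize}
\end{theorem}

There is no smallness assumption in (ii) or (iii). The next result shows that degenerate regular shocks cannot produce the same cusp with a lower codimension.

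\begin{theorem}\label{thm:opt}
Let $\bar\sU_0\in H^\infty$ form any regular shock with cusp exponent $\frac1{2n+1}$, and let $N\ge N_0$. There are a neighborhood $\mathcal O$ of $\bar\sU_0$ in $H^N$ and a finite dimensional subspace $\mathcal V\subset H^N$ such that, in every affine space parallel to $\mathcal V$, the data in $\mathcal O$ with cusp exponent $\frac1{2n+1}$ form a set of Hausdorff dimension at most $\dim\mathcal V-(n-1)(d+1)$.
\end{theorem}

Both results depend on the stability of regular shocks.

\begin{theorem}\label{thm:open}
For $N\ge d+7$, the data that form a regular shock are an open subset of $H^N(\R^d)$. On this set $T_*$ is locally Lipschitz, $U\in H^{N-1}((0,T_*)\times\R^d)$ and $\varphi-u\in H^N((0,T_*)\times\R^d)$.
\end{theorem}

For Euler flows near plane waves, stability and regularity in geometric coordinates are known \cite{LS18,LS24,SV}, and the construction of shocks with $n=1$ is due to \cite{BSV2,BSV3}.

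\begin{remark}
The azimuthal system of \cite{BI} is a diagonal system \eqref{eq:sys} with $d=1$ for unknowns $(w,z,a)$. When $w>z$, the speed of $w$ is the largest, and it is simple and genuinely nonlinear. The rigid rotations $a=0$, $(w+z)^2=\frac{\gamma-1}2(w-z)^2$ are equilibria. Theorem \ref{thm:main} therefore gives azimuthal shocks of codimension $2n-2$ for every $n$. For $n=2$ the topology is $H^8$ in place of $C^8$. The angle is here a variable in $\R$. For compactly supported $\widehat U$, the solutions in (i) differ from the equilibrium on an interval of length $O(\eps)$, so they can be placed on the circle.
\end{remark}

\begin{remark}
We do not claim that every first singularity is a regular shock, and we follow solutions only up to time $T_*$. The index $N_0$ has not been optimized. For 1D Euler, \cite{NSV} requires less regularity.
\end{remark}

\subsection{Method of proof}

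We differentiate the equations $N$ times in the coordinates \eqref{eq:eik} and pass to the good unknown of Alinhac \cite{Al89}, which removes the loss of derivatives in $\varphi$. The remaining top order commutator has a component along $r$ that carries a factor $\mu$. Its other components are absorbed by a weight increasing in $u$, which is possible because $\lambda$ is the largest eigenvalue. As a result the time weight $(T-t)^2$ suffices for every $N$, and Hardy's inequality removes this weight at the cost of one derivative.

Singular time weights appear in \cite{Al89,Al99,SV}. The weight in $u$ and the Hardy inequality play the roles of the characteristic fluxes and the descent scheme of \cite{Ch07}. We include derivatives with respect to the data in the same estimate. The manifold $\mathcal M$ is then obtained, as in \cite{NSV}, by applying the implicit function theorem to a jet of $\mu$. The necessary transversality is proved by solving the linearized equations backwards from the singular point.

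\subsection{Notational conventions}

The index $i$ runs over $\{0,2,\dots,d\}$ and is summed when repeated, with $\p_0=\p_t$, $\p_j=\p_{y_j}$ and $A_0=I$. Derivatives of $U$, $\varphi$ and $\mu$ are taken in the coordinates $(t,u,y)$.

Given $h\in H^N$, we consider the data $\sU_0+sh$ and write $\p_s$ for the derivative at $s=0$. From now on $\p^\alpha$ denotes a derivative in $(s,t,u,y)$ \emph{containing $\p_s$ at most twice}. Norms never involve integration in $s$.

For $\eps\ge0$, the \emph{$\eps$-system} is obtained from \eqref{eq:sys} by replacing $A_2,\dots,A_d,G$ with $\eps A_2,\dots,\eps A_d,\eps G$. It satisfies our assumptions on the set $\{(U,q):(U,\eps q)\in\cW\}$. Everything below applies to it, locally uniformly in $\eps$, and we suppress $\eps$ from the equations.

\section{Preliminaries to the analysis}

\subsection{Local theory}

The following facts are part of the standard theory of symmetric hyperbolic systems \cite{Ka,Ma}. One applies that theory to \eqref{eq:sys}, and then to the gradient of the eikonal function $u(t,x)$, whose equation has scalar principal part and a source linear in $\nabla_x\sU$. Derivatives in $s$ solve the linearized equations.

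\begin{lemma}\label{l:local}
Let $N\ge d+7$ and $\sU_0,h\in H^N$. The maximal time $T_*$ is positive and independent of $N$, and $\p^\alpha\Psi\in C([0,T_*);L^2)$ for $|\alpha|\le N$. If $T_*<\infty$, $\Psi$ is bounded in $C^2$, and $(U,\nabla_y\varphi)$ stays in a compact subset of $\cW$, then $\inf_{t<T_*}\mu=0$.

If $T<T_*$, then the solutions for all nearby $(\sU_0,\eps)$ exist on $[0,T]$. For $|\alpha|<N-\frac{d+1}2$, the function $\p^\alpha\Psi\in L^\infty([0,T]\times\R^d)$ depends continuously on $(\sU_0,h,\eps)$.
\end{lemma}

\subsection{Derivation of equations}

For arbitrary functions $(U,\varphi)$ define
\[
Q=A_i\p_iU-G(U),\qquad B=A_1-(\p_i\varphi)A_i,\qquad E(U,\varphi)=\mu Q+B\p_uU .
\]
By the chain rule, $E$ is $\mu$ times the residual of \eqref{eq:sys}. For a solution we have $B=A(U,\nabla_y\varphi)-\lambda I$, and hence
\begin{equation}\label{eq:basic}
E=0,\qquad Br=0,\qquad \ell B=0,\qquad \ell Q=0 .
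\end{equation}
The matrix $SB$ is symmetric, and it is negative definite on $\ker\ell$ because $\lambda$ is the largest eigenvalue. Since $B\p_uU=-\mu Q$, it follows that
\begin{equation}\label{eq:Uu}
\p_uU=(\ell\,\p_uU)\,r+O(\mu)
\end{equation}
whenever $Q$ is bounded and $(U,\nabla_y\varphi)$ stays in a compact subset of $\cW$.

Let $L=\p_t-\lambda_q\cdot\nabla_y$. Differentiating $Ar=\lambda r$ in $q$ and $U$, and \eqref{eq:eik} in $u$, gives
\begin{equation}\label{eq:L}
(\ell A_ir)\p_i=L,\qquad \ell\,(r\cdot\p_UA)\,r=\lambda_Ur,\qquad L\mu=\lambda_U\p_uU .
\end{equation}

\subsection{The good unknown}

Write $E'[U',\varphi']$ for the linearization of $E$ at a solution, and put
\begin{equation}\label{eq:calL}
\cL V=E'[V,0]=\mu A_i\p_iV+B\p_uV+(V\cdot\p_UA)\p_uU+\mu\big((V\cdot\p_UA_i)\p_iU-V\cdot\p_UG\big).
\end{equation}
In the variables $(t,x)$, the operator $\mu^{-1}\cL$ is the linearization of \eqref{eq:sys}.

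\begin{lemma}\label{l:good}
Let $\theta=\varphi'/\mu$ and $V=U'-\theta\p_uU$. Then
\[
E'[U',\varphi']=\cL V,\qquad L\varphi'-\lambda_UU'=\mu L\theta-\lambda_UV .
\]
\end{lemma}

\begin{proof}
Write $E=A_i(\p_u\varphi\,\p_iU-\p_i\varphi\,\p_uU)+A_1\p_uU-\p_u\varphi\,G$. Under the variation $(\theta\p_uU,\theta\p_u\varphi)$ the terms containing $\p_i\theta$ cancel, and the rest is $\p_u(\theta E)=0$. This gives the first identity. The second follows from the formula for $L\mu$ in \eqref{eq:L}.
\end{proof}

\section{Bootstrap assumptions}

Fix $N\ge d+7$, constants $\Lambda\ge1$ and $c_0\in(0,1)$, and a compact set $\mathcal K\subset\cW$. Let $T<T_*$. We assume that $T$, $\|\sU_0\|_{H^N}$ and $\|h\|_{H^N}$ are at most $\Lambda$, and that on $[0,T]\times\R^d$
\begin{gather}
(U,\nabla_y\varphi)\in\mathcal K,\qquad |\p^\alpha\Psi|\le\Lambda\quad\text{for }|\alpha|\le k_N,\label{eq:B1}\\
\mu\le c_0\quad\Longrightarrow\quad \p_t\mu\le-c_0\ \text{ and }\ |u|\le\Lambda .\label{eq:B2}
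\end{gather}
The top order and lower order quantities are, pointwise,
\[
\cH=\sum_{|\alpha|=N}|\p^\alpha U|,\qquad
\cR=\sum_{|\alpha|\le N-1}|\p^\alpha U|+\sum_{|\alpha|\le N}|\p^\alpha(\varphi-u)| .
\]

\begin{proposition}\label{p:apriori}
Under these assumptions $\|\cR\|_{L^2([0,T]\times\R^d)}\le C$, where $C$ depends only on $N,\Lambda,c_0,\mathcal K$ and the system.
\end{proposition}

The point is that $C$ does not depend on $\inf\mu$. If $T$ is bounded below, Sobolev embedding on the slab gives uniform H\"older bounds in $(t,u,y)$ for
\begin{equation}\label{eq:holder}
\p^\alpha U\ \text{ with }|\alpha|<N-\tfrac{d+3}2,\qquad\p^\alpha(\varphi-u)\ \text{ with }|\alpha|<N-\tfrac{d+1}2 .
\end{equation}
Since $N\ge d+7$, we have $k_N\le k_{N+1}<N-\frac{d+3}2$. So \eqref{eq:holder} covers all the derivatives in \eqref{eq:B1}.

\section{Energy estimates}

Until the end of Section \ref{s:weighted}, $\tau=T-t$, and the constants $c,C$ and those in $O(\cdot)$ depend only on the quantities listed in Proposition \ref{p:apriori}. We will use the elementary inequality
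\begin{equation}\label{eq:Glaeser}
|\nabla f|^2\le2\|\nabla^2f\|_{L^\infty}f\qquad\text{for }f\ge0\text{ on }\R^d .
\end{equation}

\subsection{Estimates for the Jacobian}

\begin{lemma}\label{l:mu}
We have $\mu\ge c\tau$ and $2\mu/\tau+L\mu\ge c-C\mu$.
\end{lemma}

\begin{proof}
Where $\mu\ge c_0$ both bounds are immediate. Suppose that $\mu(t,u,y)<c_0$. By \eqref{eq:B2}, $\mu(\cdot,u,y)$ decreases at rate at least $c_0$ on $[t,T]$. Since it is positive at time $T$, we get $\mu\ge c_0\tau$. Taylor's formula gives $0<\mu+\tau\p_t\mu+C\tau^2$, so that $\mu/\tau\ge-\p_t\mu-C\mu$. By \eqref{eq:Glaeser}, $L\mu\ge\p_t\mu-C\sqrt\mu$. Therefore
\[
2\mu/\tau+L\mu\ge-\p_t\mu-C\mu-C\sqrt\mu\ge c_0/2-C'\mu .\qedhere
\]
\end{proof}

\subsection{Forcing estimates}

For $|\alpha|=N$ set
\[
\theta_\alpha=\p^\alpha\varphi/\mu,\qquad V_\alpha=\p^\alpha U-\theta_\alpha\p_uU .
\]

\begin{lemma}\label{l:force}
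For $|\alpha|=N$ and $|\beta|\le N$,
\begin{gather}
|\cL V_\alpha|\le C(\cH+\cR),\qquad |\ell\,\cL V_\alpha|\le C(\mu\cH+\cR),\label{eq:F1}\\
|L\p^\beta(\varphi-u)|\le C(\cH+\cR),\qquad \mu|L\theta_\alpha|\le C(|V_\alpha|+\cR).\label{eq:F2}
\end{gather}
\end{lemma}

\begin{proof}
The expression $E$ is a smooth function of $U$, $DU$ and $D\varphi$, where $D=(\p_t,\p_u,\nabla_y)$. By the chain rule, $\p^\alpha E$ is a sum of bounded coefficients times products of factors $\p^{\beta_k}U$, $\p^{\beta_k}DU$ or $\p^{\beta_k}D\varphi$, with $|\beta_k|\ge1$ and $\sum\beta_k=\alpha$. The terms with one factor add up to $E'[\p^\alpha U,\p^\alpha\varphi]=\cL V_\alpha$.

In any other term, all factors except one of highest order have $|\beta_k|\le N/2$, and are bounded by \eqref{eq:B1}. The remaining factor is $O(\cR)$ unless it is $\p^{\beta}DU$ with $|\beta|=N-1$. Hence
\begin{equation}\label{eq:comm}
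\cL V_\alpha=-\sum_e\alpha_e\Big(\p_e(\mu A_i)\,\p^{\alpha-e}\p_iU+(\p_eB)\,\p^{\alpha-e}\p_uU\Big)+O(\cR),
\end{equation}
where $e$ runs over the variables $s,t,u,y_2,\dots,y_d$. This proves the first bound in \eqref{eq:F1}.

Now let $|\beta|=N-1$, and apply $\p^\beta$ to $\ell Q=0$ and to $E=0$. Counting derivatives in the same way,
\[
\ell A_i\p^\beta\p_iU=O(\cR),\qquad B\p^\beta\p_uU=-\mu A_i\p^\beta\p_iU+O(\cR)=O(\mu\cH+\cR).
\]
Moreover
\[
\ell\,\p_e(\mu A_i)=(\p_e\mu)\,\ell A_i+O(\mu),\qquad \ell\,\p_eB=-(\p_e\ell)B,
\]
the latter because $\ell B=0$. Multiplying \eqref{eq:comm} by $\ell$ now gives the second bound in \eqref{eq:F1}.

Finally, \eqref{eq:eik} gives $L\p^\beta(\varphi-u)=\lambda_U\p^\beta U+O(\cR)$ for $|\beta|\le N$. For $\beta=0$ this uses $\lambda(0,0)=0$. Together with Lemma \ref{l:good}, this proves \eqref{eq:F2}.
\end{proof}

Decompose a vector as $V=wr+V^\perp$ with $w=\ell V$. Then $SV\cdot V=w^2+SV^\perp\cdot V^\perp$ and $-SBV\cdot V\ge c|V^\perp|^2$.

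\begin{lemma}\label{l:identity}
For every $V$,
\[
2SV\cdot\cL V=\p_i(\mu SA_iV\cdot V)+\p_u(SBV\cdot V)+(L\mu)w^2+O\big(|V||V^\perp|+\mu|V|^2\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:calL} and the symmetry of $SA_i$ and $SB$, the left side equals the two divergence terms plus a bounded quadratic form in $V$. It suffices to evaluate this form at $V=r$ modulo $O(\mu)$, where it equals
\[
-(\p_i\mu)\,\ell A_ir-\p_u(SB)r\cdot r+2\ell\,(r\cdot\p_UA)\p_uU .
\]
The first term is $-L\mu$ by \eqref{eq:L}. The second vanishes, as one sees by differentiating $SBr=0$ and pairing with $r$. By \eqref{eq:Uu} and \eqref{eq:L}, the third is $2\lambda_U\p_uU+O(\mu)=2L\mu+O(\mu)$.
\end{proof}

\subsection{Weighted estimates}\label{s:weighted}

Fix a smooth, bounded, nondecreasing function $\chi(u)$ with bounded derivative and with $\chi'=1$ on $[-\Lambda,\Lambda]$. For large constants $K$ and $M\ge K/c_0$ define
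\[
\Omega=e^{K\chi(u)-Mt},\qquad \|f\|^2=\int_0^T\!\!\int_{\R^d}\Omega|f|^2\,du\,dy\,dt .
\]
Constants $C$ are independent of $K$ and $M$, while $C_K$ may depend on $K$. At $t=0$ we have $\mu=1$, so the equations bound $\p^\alpha\Psi(0)$ in $L^2$ for $|\alpha|\le N$. All the norms below are finite because $T<T_*$. The integrations by parts are justified by Friedrichs' lemma: the functions and their images under the operators lie in $L^2$, and the coefficients are Lipschitz.

\begin{lemma}\label{l:Hardy}
Let $\mathsf D$ be $\p_t$ or $L$, and let $m\in\{0,1\}$. For large $M$,
\[
\|\tau^mf\|^2+M\|\tau^{m+\frac12}f\|^2\le C\|\tau^{m+1}\mathsf Df\|^2+C_K\|f(0)\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
We have $\mathsf D\Omega=-M\Omega$, and $\mathsf D$ has bounded divergence. Integrating $\mathsf D(\tau^{2m+1}\Omega|f|^2)$ gives
\[
(2m+1)\|\tau^mf\|^2+(M-C)\|\tau^{m+\frac12}f\|^2\le2\|\tau^mf\|\,\|\tau^{m+1}\mathsf Df\|+C_K\|f(0)\|_{L^2}^2 ,
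\]
and Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:apriori}]
Set
\[
\mathcal E^2=\sum_{|\alpha|=N}\Big(\|\tau V_\alpha\|^2+K\|\tau V_\alpha^\perp\|^2+M\|\tau\sqrt\mu\,V_\alpha\|^2\Big).
\]
Apply Lemma \ref{l:Hardy} with $m=0$ to each term of $\cR$, using $\p_t$ for the derivatives of $U$ and $L$ for those of $\varphi-u$. By \eqref{eq:F2},
\[
\|\cR\|^2+M\|\tau^{\frac12}\cR\|^2\le C\|\tau\cH\|^2+C\|\tau\cR\|^2+C_K .
\]
Next apply it with $m=1$ to $\theta_\alpha$. By \eqref{eq:F2} and $\mu\ge c\tau$,
\[
\|\tau\theta_\alpha\|^2\le C\|\tau V_\alpha\|^2+C\|\tau\cR\|^2+C_K .
\]
Since $\p^\alpha U=V_\alpha+\theta_\alpha\p_uU$ and $\tau\le\Lambda$, for large $M$ these two inequalities imply
\begin{equation}\label{eq:lower}
\|\tau\cH\|+\|\cR\|+M^{\frac12}\|\tau\cR\|\le C\mathcal E+C_K .
\end{equation}

Now multiply the identity of Lemma \ref{l:identity} for $V=V_\alpha$ by $\tau^2\Omega$ and integrate. There is no boundary term at $t=T$, and the one at $t=0$ is at most $C_K$. The two divergence terms and the term $(L\mu)w^2$ contribute at least
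\[
\iint\tau^2\Omega\Big[\Big(\frac{2\mu}\tau+L\mu\Big)w^2+cM\mu|V|^2+cK\chi'|V^\perp|^2\Big]-C_K .
\]
By \eqref{eq:B2} we have $M\mu+K\chi'\ge K$ everywhere. Together with Lemma \ref{l:mu}, this shows that for large $M$ the sum of these contributions over $\alpha$ is at least $c\mathcal E^2-C_K$.

On the other hand, \eqref{eq:F1} gives
\[
|SV\cdot\cL V|\le|w||\ell\,\cL V|+C|V^\perp||\cL V|\le C\cH\big(\mu|V|+|V^\perp|\big)+C\cR|V| .
\]
We have $\|\tau V^\perp\|\le K^{-\frac12}\mathcal E$ and $\|\tau\mu V\|\le CM^{-\frac12}\mathcal E$. Using these bounds and \eqref{eq:lower}, for this term and for the error in Lemma \ref{l:identity}, we obtain
\[
c\,\mathcal E^2\le C_K+C\big(K^{-\frac12}+M^{-\frac12}\big)\,\mathcal E\,(\mathcal E+C_K).
\]
Fix $K$ large and then $M$ large. Then $\mathcal E$ is bounded, and so is $\|\cR\|$ by \eqref{eq:lower}. The weight $\Omega$ is now comparable to $1$.
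\end{proof}

\subsection{Closing the bootstrap}

\begin{proposition}\label{p:stable}
Let $N\ge d+7$, and let $\bar\sU_0\in H^N$ form a regular shock at time $\bar T$ for the $\bar\eps$-system. There is $\delta>0$ such that the following hold when $\|\sU_0-\bar\sU_0\|_{H^N}+|\eps-\bar\eps|<\delta$ and $\|h\|_{H^N}\le\delta$.
\begin{enumerate}
\item The data $\sU_0$ form a regular shock. The bound on $\cR$ and the bounds \eqref{eq:holder} hold uniformly on $[0,T_*]\times\R^d$, and $\mu\ge c(T_*-t)$.
\item The time $T_*$ depends continuously on $(\sU_0,\eps)$. So do the derivatives in \eqref{eq:holder} that do not contain $\p_s$, evaluated at time $\min(t,T_*)$, in the uniform norm.
\item For fixed $\eps$, the time $T_*$ is Lipschitz in $\sU_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the reference solution.} By compactness there are $c_0$ and $\Lambda$ such that $\bar\mu\le2c_0$ implies $\p_t\bar\mu\le-2c_0$ and $|u|\le\Lambda$. Take $h=0$. Proposition \ref{p:apriori} with $d+7$ in place of $N$ applies uniformly for $T<\bar T$. By \eqref{eq:holder}, it bounds the derivatives of order at most $k_{d+8}$. Repeating this argument, we reach the given $N$. So $\bar\Psi$ satisfies \eqref{eq:holder} on $[0,\bar T]$.

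\emph{Step 2: nearby solutions.} Let
\[
\Delta(t)=\max_{|\alpha|\le k_N}\big\|\p^\alpha\Psi(t)-(\p^\alpha\bar\Psi)(\min(t,\bar T))\big\|_{L^\infty},
\]
where the $s$-derivatives of $\bar\Psi$ are zero. Fix $\delta_0\le c_0$ so small that, for $\eps$ near $\bar\eps$, the bound $\Delta\le\delta_0$ on $[0,T]$ implies \eqref{eq:B1} and \eqref{eq:B2} with fixed $\Lambda$ and $\mathcal K$.

Let $0<\sigma<\min(1,\bar T/2)$. By Lemma \ref{l:local}, for small $\delta$ we have $T_*>\bar T-\sigma$ and $\Delta\le\delta_0/4$ on $[0,\bar T-\sigma]$. Suppose that $\Delta\le\delta_0$ on $[0,T]$, where $\bar T-\sigma\le T<\min(T_*,\bar T+\sigma)$. The H\"older bounds \eqref{eq:holder} for $\Psi$ and $\bar\Psi$ give
\[
\Delta\le\delta_0/4+C\sigma^{\beta}\quad\text{on }[0,T],
\]
with $C$ and $\beta>0$ independent of $\sigma$, $\delta$ and $T$. Choose $\sigma$ so that $C\sigma^\beta\le\delta_0/4$, and then choose $\delta$. By continuity, $\Delta\le\delta_0/2$ for all $t<\min(T_*,\bar T+\sigma)$.

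There is a point with $t_1<\bar T$ at which $\bar\mu<c_0\sigma$. For small $\delta$ the same holds for $\mu$. By \eqref{eq:B2}, $\mu$ cannot stay positive until time $t_1+\sigma$. Hence $T_*<\bar T+\sigma$, and the estimates hold on all of $[0,T_*)$. They show that $\Psi$ extends to the closed slab and decays at infinity. By Lemma \ref{l:local}, $\mu(T_*,\cdot)$ has a zero, and $\p_t\mu\le-c_0$ at every zero. Letting $T\to T_*$ in Lemma \ref{l:mu} completes the proof of (1).

Since $\sigma$ can be taken arbitrarily small, Lemma \ref{l:local} and the uniform H\"older bounds give (2) at $(\bar\sU_0,\bar\eps)$. The same argument applies at every nearby point.

\emph{Step 3: the blow-up time.} We have $c(T_*-t)\le\min\mu(t,\cdot)\le C(T_*-t)$. By homogeneity, $|\p_s\mu|\le C\|h\|_{H^N}$ for every $h$. On the segment from $\sU_0$ to $\sU_0'$, let $T_*$ attain its minimum $T''$ at $\sU_0''$. For $t<T''$ we may integrate $\p_s\mu$ along the segment. Comparing $\sU_0$ with $\sU_0''$ and letting $t\to T''$ gives
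\[
0\le T_*(\sU_0)-T''\le C\|\sU_0-\sU_0'\|_{H^N}.
\]
The same bound holds for $T_*(\sU_0')$, which proves (3).
\end{proof}

This proves Theorem \ref{thm:open}. In particular, a regular shock arising from $H^\infty$ data is $C^\infty$ in the coordinates $(t,u,y)$ up to time $T_*$.

\section{Analysis at the singular point}

From now on $N\ge N_0$ and $\tau=T_*-t$. By \eqref{eq:holder}, the derivatives $\p^\alpha(\varphi-u)$ with $|\alpha|\le2n+2$ are bounded and H\"older continuous. For a function $f(t,u,y)$ define the jet
\[
J[f]=\Big((\p_u^jf)_{0\le j<2n},\ (\p_u^j\nabla_yf)_{0\le j<n}\Big)\in\R^{n(d+1)} .
\]
Since $\mu(T_*,\cdot)\ge0$, its order of vanishing in $u$ is even when finite, and \eqref{eq:Glaeser} shows that
\begin{equation}\label{eq:Jzero}
J[\mu](\xi_*)=0\quad\text{at every singular point $\xi_*$ of order at least $n$}.
\end{equation}
At any singular point, $\mu(T_*,\cdot)$ has a minimum, so $L\mu=\p_t\mu=-\kappa<0$. By \eqref{eq:Uu} and \eqref{eq:L}, it follows that $\lambda_Ur\neq0$ there and
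\begin{equation}\label{eq:Uustar}
\p_uU(\xi_*)=-\kappa r_*\neq0 .
\end{equation}

\subsection{The cusp and the profile}

\begin{lemma}\label{l:cusp}
Suppose that the largest order of a singular point of a regular shock is $m\le n$. Then the cusp exponent is $\frac1{2m+1}$, and it is attained. If the data are in $H^\infty$ and some singular point has order greater than $n$, possibly infinite, then the cusp exponent is at most $\frac1{2n+3}$.
\end{lemma}

\begin{proof}
By compactness and uniform continuity there is $\delta>0$ with the following property. For all $t\le T_*$ and $y$, on every $u$-interval of length at most $\delta$ we have $|\p_u^j\varphi|\ge\delta$ for some $1\le j\le2m+1$. Take the $j$th finite difference of $\varphi$ with step $|u-u'|/j$. Since $\varphi$ is monotone in $u$, we obtain
\[
|\varphi(t,u,y)-\varphi(t,u',y)|\ge c|u-u'|^{2m+1}\qquad\text{for }|u-u'|\le\delta .
\]
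The functions $U$ and $\varphi$ are Lipschitz in $(u,y)$, and $U$ is bounded. Hence $\sU$ is bounded in $C^{\frac1{2m+1}}$.

Conversely, at a singular point of order at least $m$ we have $|\varphi(T_*,u,y_*)-\varphi(\xi_*)|\le C|u-u_*|^{2m+1}$. By \eqref{eq:Uustar}, $|U(T_*,u,y_*)-U(\xi_*)|\ge c|u-u_*|$ near $u_*$. This excludes any larger exponent. With $m=n+1$ it also proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
The cusp exponent is given by Lemma \ref{l:cusp}. The chain rule and \eqref{eq:Uu} give \eqref{eq:grad}. The rate $\tau^{-1}$ follows from $\mu\ge c\tau$, from $\mu(t,u_*,y_*)\le C\tau$, and from \eqref{eq:Uustar}.

Put $u=u_*+\tau^{\frac1{2n}}\zeta$ and $y=y_*+\tau^{\frac12}Y$. By \eqref{eq:Jzero} and Taylor's formula,
\[
\tau^{-1}\mu(t,u,y)\to\kappa+P(\zeta,Y)
\]
locally uniformly in $(\zeta,Y)$. Therefore
\[
X:=\tau^{-\frac{2n+1}{2n}}\big(\varphi(t,u,y)-\varphi(t,u_*,y)\big)\to\int_0^\zeta\big(\kappa+P(\zeta',Y)\big)\,d\zeta' .
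\]
These functions of $\zeta$ are increasing, and the limit is a homeomorphism of $\R$. So their inverses converge locally uniformly, and by \eqref{eq:profile} the limiting inverse is $\zeta=-W_\cP(X,Y)/\kappa$. Finally, \eqref{eq:Uustar} gives $\tau^{-\frac1{2n}}(U(t,u,y)-U(t,u_*,y))\to-\kappa\zeta r_*$, which proves \eqref{eq:limit}.
\end{proof}

\subsection{A criterion for shocks of type $n$}

Extend $\mu$ beyond the blow-up time by
\[
\widehat\mu(t)=\mu(t)\quad(t\le T_*),\qquad\widehat\mu(t)=\mu(T_*)+(t-T_*)\p_t\mu(T_*)\quad(t>T_*).
\]
By Proposition \ref{p:stable}, $\widehat\mu(t,\cdot)\in C^{2n}(\R^d)$ depends continuously on $(\sU_0,\eps,t)$.

\begin{lemma}\label{l:criterion}
Let $\bar\sU_0$ form a shock of type $n$ for the $\bar\eps$-system, with singular point $\bar\xi$, and let $C_1>0$. Let $(\sU_0,\eps,\xi)$ be close enough to $(\bar\sU_0,\bar\eps,\bar\xi)$, where $\xi=(t,u,y)$, and suppose that
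\[
|J[\widehat\mu](\xi)|\le C_1(t-T_*)_+^2 .
\]
Then $t=T_*$, and $\sU_0$ forms a shock of type $n$ with singular point $\xi$.
\end{lemma}

\begin{proof}
Expand $\widehat\mu(t,u+\zeta,y+Y)$ to second order in $Y$. Then expand the term of degree zero to order $2n$ in $\zeta$, and the term of degree one to order $n$. The coefficients of the Lagrange remainders are close to those of the positive definite form $\bar P$. Hence there is a fixed $\varrho>0$ such that, for $|\zeta|+|Y|\le\varrho$,
\begin{equation}\label{eq:pos}
\widehat\mu(t,u+\zeta,y+Y)\ge c\,(\zeta^{2n}+|Y|^2)-C|J[\widehat\mu](\xi)| .
\end{equation}
By Proposition \ref{p:stable}, this neighborhood contains all the zeros of $\mu(T_*,\cdot)$.

If $t>T_*$, then at such a zero \eqref{eq:pos} gives $-c_0(t-T_*)\ge-CC_1(t-T_*)^2$. This is impossible when $t-T_*$ is small. So $t\le T_*$ and $J[\mu](\xi)=0$. In particular $\mu(\xi)=0$, which forces $t=T_*$. By \eqref{eq:pos} there is no other singular point. The form $P$ is close to $\bar P$, and so is positive definite.
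\end{proof}

Split $J=(J_{\rm I},J_{\rm II})$, where $J_{\rm I}[f]=(f,\p_u^{2n-1}f,\nabla_yf)\in\R^{d+1}$ and $J_{\rm II}$ consists of the other $(n-1)(d+1)$ components. For a shock of type $n$,
\begin{equation}\label{eq:inv}
D_\xi J_{\rm I}[\mu](\xi_*)\ \text{ is invertible}.
\end{equation}
Indeed, its first row is $(-\kappa,0,0)$. For $n=1$ the remaining block is the Hessian of $P$. For $n\ge2$ we have $\p_u\nabla_y\mu(\xi_*)=0$, so that block is triangular, with diagonal entries $\p_u^{2n}\mu>0$ and $\nabla_y^2\mu>0$.

\subsection{Transversality}

\begin{proposition}\label{p:trans}
Let $\sU_0\in H^\infty$ form a regular shock, and let $\xi_*$ be a singular point of order $n$. The vectors $J[\p_s\mu](\xi_*)$, as $h$ ranges over $H^\infty$, together with $J[\p_u\mu](\xi_*)$, span $\R^{n(d+1)}$.
\end{proposition}

\begin{proof}
Let $\pi(u,y)$ be any polynomial. We will find $h$ such that $J[\p_s\mu](\xi_*)-J[\p_u\pi](\xi_*)$ is a multiple of $J[\p_u\mu](\xi_*)$. This suffices, because $J[\p_u\pi](\xi_*)$ is arbitrary. We call a function \emph{flat} if it vanishes to infinite order at $\xi_*$.

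\emph{Step 1: a formal solution.} Let $r^0,\ell^0,B^0,L^0$ denote $r,\ell,B,L$ frozen at $\xi_*$, and put $\Pi=I-r^0\ell^0$. Consider the linearized equations
\begin{equation}\label{eq:formal}
L\varphi'-\lambda_UU'=0,\qquad\Pi E'[U',\varphi']=0,\qquad(\ell Q)'[U',\varphi']=0 .
\end{equation}
Write $U'=wr^0+z$ with $z\in\ker\ell^0$. Since $\mu(\xi_*)=0$, their first order parts frozen at $\xi_*$ are
\[
L^0\varphi',\qquad B^0\p_uz+(\text{derivatives of }\varphi'),\qquad L^0w+(\text{derivatives of }z\text{ and }\varphi').
\]
This system is triangular, and $B^0$ is invertible on $\ker\ell^0$. For any right side that is a homogeneous polynomial of degree $k$ in $\xi-\xi_*$, we can therefore solve successively for $\varphi'$, $z$ and $w$, homogeneous of degree $k+1$. We may prescribe $\varphi'|_{t=T_*}$, because $L^0$ is transverse to $\{t=T_*\}$. All other contributions to degree $k$ in \eqref{eq:formal} involve only terms of degree at most $k$ of the unknowns. By induction, \eqref{eq:formal} has a formal power series solution with $\varphi'|_{t=T_*}=\pi$. By Borel's lemma, this is the Taylor series of a smooth, compactly supported pair $(U^\flat,\varphi^\flat)$.

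For arbitrary $(U,\varphi)$ we have $\ell E=\mu\,\ell Q+(\lambda-\p_t\varphi)\,\ell\,\p_uU$. Linearizing this identity shows that $\ell E'[U^\flat,\varphi^\flat]$ is flat. Since $\Pi E'[U^\flat,\varphi^\flat]$ is flat too, both
\[
F=E'[U^\flat,\varphi^\flat]\qquad\text{and}\qquad f=L\varphi^\flat-\lambda_UU^\flat
\]
are flat. For $t<T_*$ put $\theta^\flat=\varphi^\flat/\mu$ and $V^\flat=U^\flat-\theta^\flat\p_uU$. Lemma \ref{l:good} gives
\[
\cL V^\flat=F,\qquad\mu L\theta^\flat-\lambda_UV^\flat=f .
\]

\emph{Step 2: correction in a cone.} Let $x_*=(\varphi(\xi_*),y_*)$. Choose $b$ larger than the propagation speeds of \eqref{eq:sys}, and larger than the speeds in $x$ of the integral curves of $L$ and of the curves on which $(u,y)$ is constant. For $k=1,2$ let $\mathcal C_k=\{|x-x_*|\le kb\tau\}$. In $\mathcal C_2$ we have $|y-y_*|\le C\tau$ and $|\varphi(T_*,u,y_*)-\varphi(\xi_*)|\le C\tau$. Since $\xi_*$ has order $n$, it follows that $|\xi-\xi_*|\le C\tau^{\frac1{2n+1}}$ there.

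Call a function on $\{t<T_*\}$ \emph{negligible} if each of its derivatives is $O(\tau^j)$ in $L^2(\R^d)$ for every $j$. Because $\mu\ge c\tau$, this notion is the same in both coordinate systems, and it is preserved under division by $\mu$. Let $\psi$ be a smooth function of $(x-x_*)/(b\tau)$, equal to $1$ on $\mathcal C_1$ and supported in $\mathcal C_2$. Then $\psi F$ and $\psi f$ are negligible.

We claim that $\cL V^\sharp=\psi F$ has a negligible solution. Work in the variables $(t,x)$. There the first derivatives of $\sU$ are $O(\tau^{-1})$, and each higher derivative is bounded by a power of $\tau^{-1}$. Solve backwards with zero data at time $T_*-\sigma$. For norms $|\cdot|_k$ defined with the symmetrizer and uniformly equivalent to those of $H^k$, the usual energy estimate reads
\[
-\frac d{dt}|V^\sharp|_k\le\frac{C_k}\tau|V^\sharp|_k+C_k\tau^{-C_k}|V^\sharp|_{k-1}+|\psi F/\mu|_k ,
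\]
where the middle term is absent for $k=0$. Gr\"onwall's inequality from a later time $t'$ to $t$ loses only the factor $((T_*-t)/(T_*-t'))^{C_k}$. By induction on $k$, we get $|V^\sharp|_k\le C_{k,j}\tau^j$ for every $j$, uniformly in $\sigma$. A weak limit as $\sigma\to0$ proves the claim, with time derivatives recovered from the equation.

Integrating backwards along $L$, whose coefficients are smooth on the closed slab, we also obtain a negligible solution of $\mu L\theta^\sharp=\lambda_UV^\sharp+\psi f$. The differences $V=V^\flat-V^\sharp$ and $\theta=\theta^\flat-\theta^\sharp$ satisfy
\begin{equation}\label{eq:cone}
\cL V=0,\qquad\mu L\theta=\lambda_UV\qquad\text{in }\mathcal C_1 .
\end{equation}

\emph{Step 3: the choice of $h$.} Take $h=V(0)\in H^\infty$. By Lemma \ref{l:good}, the pair $\theta_h=\p_s\varphi/\mu$, $V_h=\p_sU-\theta_h\p_uU$ solves \eqref{eq:cone} everywhere, with $V_h(0)=h$ and $\theta_h(0)=0$. Finite speed of propagation gives $V_h=V$ in $\mathcal C_1$.

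Let $\vartheta$ solve $L\vartheta=0$ with $\vartheta(0)=-\theta(0)$. This function is smooth on the closed slab. Backward integral curves of $L$ do not leave $\mathcal C_1$, so $\theta_h=\theta+\vartheta$ there. Thus
\[
\p_s\varphi=\varphi^\flat-\mu\theta^\sharp+\mu\vartheta\qquad\text{in }\mathcal C_1 .
\]
The points $(t,u_*,y_*)$ with $t<T_*$ are interior to $\mathcal C_1$. Applying $J[\p_u\,\cdot\,]$ at these points and letting $t\to T_*$ gives
\[
J[\p_s\mu](\xi_*)=J[\p_u\pi](\xi_*)+J[\p_u(\mu\vartheta)](\xi_*).
\]
By the Leibniz rule and \eqref{eq:Jzero}, the last term equals $\vartheta(\xi_*)J[\p_u\mu](\xi_*)$.
\end{proof}

\section{Proof of main theorem}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The change of variables $(t,x_1)\mapsto(t/\eps,x_1/\eps)$ turns \eqref{eq:sys} with data \eqref{eq:data} into the $\eps$-system with data $\Gamma(g+g_\sa)+\widehat U$. It rescales $t$, $u$ and $\varphi$ by the same factor and leaves $\mu$ unchanged, so it preserves shocks of type $n$. We work in the new variables.

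For $\eps=0$ and $\widehat U=0$ the solution is explicit:
\[
U=\Gamma(g+g_\sa),\qquad\varphi=u+t(g+g_\sa),\qquad\widehat\mu=1+t\,\p_u(g+g_\sa).
\]
When $\sa=0$, it forms a shock of type $n$ at $\bar\xi=(1,0,0)$. By Proposition \ref{p:stable}, the map
\[
\mathcal T_{\eps,\widehat U}(\sa,\xi)=J[\widehat\mu](\xi)\in\R^{n(d+1)}
\]
is defined and jointly continuous for $(\eps,\widehat U,\sa,\xi)$ near $(0,0,0,\bar\xi)$, with $\eps\ge0$.

The map $\mathcal T_{0,0}$ is smooth and vanishes at $(0,\bar\xi)$. There $D_\sa J_{\rm I}=0$ and $D_\sa J_{\rm II}$ is invertible, by the choice of monomials in $g_\sa$. With \eqref{eq:inv}, this shows that $\mathcal T_{0,0}$ is a local diffeomorphism. Hence it has nonzero Brouwer degree at $0$ on every sufficiently small ball around $(0,\bar\xi)$. For $\eps$ and $\widehat U$ small in terms of the ball, $\mathcal T_{\eps,\widehat U}$ has the same degree, and so has a zero $(\sa,\xi)$ in the ball. By Lemma \ref{l:criterion}, the corresponding data form a shock of type $n$ at $\xi$. Since the ball is arbitrary, we can arrange that $(\sa,\xi)\to(0,\bar\xi)$.
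\end{proof}

\subsection{The manifold of initial data}

We use the following extension theorem of Wells \cite{We}, in the form given in \cite[Section 1 and Theorem 3.4]{ALM}. Let $\mathcal D$ be a subset of a Hilbert space $H$. Suppose that $f:\mathcal D\to\R$ and $f_1:\mathcal D\to H$ satisfy, for all $a,b\in\mathcal D$,
\begin{equation}\label{eq:Whitney}
\|f_1(a)-f_1(b)\|\le C\|a-b\|,\qquad|f(a)-f(b)-\langle f_1(b),a-b\rangle|\le C\|a-b\|^2 .
\end{equation}
Then $f$ has a $C^{1,1}$ extension to $H$ whose gradient on $\mathcal D$ is $f_1$.

Let $\bar\sU_0\in H^\infty$ form a regular shock for \eqref{eq:sys}, and let $\mathcal B$ be a small ball around it in $H^N$. Define
\[
\mathcal J(\sU_0,\xi)=J[\mu](\xi)\qquad\text{on}\qquad\mathcal D=\{(\sU_0,t,u,y):\sU_0\in\mathcal B,\ \bar T/2<t<T_*(\sU_0)\}.
\]
The components of $\mathcal J$ are derivatives of $\varphi$ of order at most $2n$. By Proposition \ref{p:stable}, with homogeneity and polarization in $h$, the first and second derivatives of $\mathcal J$ in $(\sU_0,\xi)$ are uniformly bounded for $0<t<T_*$.

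Since $T_*$ is Lipschitz, any two points of $\mathcal D$ are joined within $\{0<t<T_*\}$ by a polygonal path of length comparable to their distance. To construct it, lower $t$ by a multiple of that distance when necessary, move $(\sU_0,u,y)$ along a segment, and raise $t$ again. Integration along this path gives \eqref{eq:Whitney}. We extend $\mathcal J$ to a $C^{1,1}$ map on $H^N\times\R^{d+1}$, denoted by the same letter. By continuity, its values and first derivatives at $t=T_*$ are the limits from $\mathcal D$. Taylor's formula in $t$ then gives
\begin{equation}\label{eq:compare}
|\mathcal J(\sU_0,\xi)-J[\widehat\mu](\xi)|\le C_1(t-T_*)_+^2\qquad\text{for }\sU_0\in\mathcal B,\ t>\bar T/2.
\end{equation}
By Proposition \ref{p:trans}, $D\mathcal J(\bar\sU_0,\bar\xi)$ is onto at every singular point $\bar\xi$ of order $n$.

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
By \eqref{eq:inv} and the implicit function theorem, the solutions of $\mathcal J_{\rm I}=0$ near $(\bar\sU_0,\bar\xi)$ form the graph of a $C^{1,1}$ map $\xi=\Xi(\sU_0)$. Put
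\[
\Theta(\sU_0)=\mathcal J_{\rm II}(\sU_0,\Xi(\sU_0))\in\R^{(n-1)(d+1)} .
\]
Since $D\mathcal J$ is onto, $D\mathcal J_{\rm II}$ is onto when restricted to $\ker D\mathcal J_{\rm I}$. So $\Theta$ is a $C^{1,1}$ submersion on a small neighborhood $\mathcal O$ of $\bar\sU_0$, and $\mathcal M=\mathcal O\cap\Theta^{-1}(0)$ is a submanifold of codimension $(n-1)(d+1)$.

If $\sU_0\in\mathcal M$, then \eqref{eq:compare} and Lemma \ref{l:criterion} show that $\sU_0$ forms a shock of type $n$.

Now let $\sU_0\in\mathcal O\setminus\mathcal M$. By Proposition \ref{p:stable} it forms a regular shock whose singular points are all close to $\bar\xi$. At these points $\p_u^{2n}\mu>0$, so their order is at most $n$. If one of them had order $n$, then $\mathcal J$ would vanish there by \eqref{eq:Jzero}, and $\sU_0$ would belong to $\mathcal M$. So the largest order is some $m<n$, and Lemma \ref{l:cusp} applies.
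\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
By Lemma \ref{l:cusp}, the largest order of a singular point of the reference solution is $n$. The set $\Sigma$ of its singular points of order $n$ is compact. Hence there is a finite dimensional $\mathcal V$ such that $D\mathcal J$ restricted to $\mathcal V\times\R^{d+1}$ is onto throughout $\mathcal O\times\Sigma'$, for some neighborhoods $\mathcal O$ of $\bar\sU_0$ and $\Sigma'$ of $\Sigma$.

By Proposition \ref{p:stable} and compactness, after shrinking $\mathcal O$ all singular points of data in $\mathcal O$ have order at most $n$, and those of order $n$ lie in $\Sigma'$. By Lemma \ref{l:cusp} and \eqref{eq:Jzero}, the data in $\mathcal O$ with cusp exponent $\frac1{2n+1}$ lie in the projection of $\{\mathcal J=0\}\cap(\mathcal O\times\Sigma')$. Over an affine space parallel to $\mathcal V$, this zero set is empty or a $C^1$ manifold of dimension $\dim\mathcal V+(d+1)-n(d+1)$. Projection does not increase Hausdorff dimension.
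\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Apply Theorem \ref{thm:main}(i) with $\widehat U\in C_c^\infty$, and then parts (ii) and (iii). By \eqref{eq:grad} and \eqref{eq:Euler:r}, the unbounded part of $\nabla v$ is a multiple of the symmetric matrix $\nu\otimes\nu$, and $\nabla\eta$ has no unbounded part. Hence the vorticity and the entropy gradient remain bounded.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS1} L. Abbrescia and J. Speck, \emph{The emergence of the singular boundary from the crease in 3D compressible Euler flow}, arXiv:2207.07107.
\bibitem{AS2} L. Abbrescia and J. Speck, \emph{The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow}, arXiv:2609.03101.
\bibitem{Al89} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).
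\bibitem{Al95} S. Alinhac, \emph{Blowup for nonlinear hyperbolic equations}, Birkh\"auser, 1995.
\bibitem{Al99} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149 (1999).
\bibitem{ACG} J. Anderson, S. Chaturvedi and C. Graham, \emph{Shock formation in 1D conservation laws I: Inviscid structure}, arXiv:2506.17148.
\bibitem{ALM} D. Azagra, E. Le Gruyer and C. Mudarra, \emph{Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. 274 (2018); arXiv:1706.02235.
\bibitem{BI} T. Buckmaster and S. Iyer, \emph{Formation of unstable shocks for 2D isentropic compressible Euler}, Comm. Math. Phys. 389 (2022); arXiv:2007.15519.
\bibitem{BSV1} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Formation of shocks for 2D isentropic compressible Euler}, Comm. Pure Appl. Math. 75 (2022).
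\bibitem{BSV2} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{BSV3} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Shock formation and vorticity creation for 3D Euler}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{Ch07} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, EMS, 2007.
\bibitem{CGM} C. Collot, T.-E. Ghoul and N. Masmoudi, \emph{Singularity formation for Burgers' equation with transverse viscosity}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{EF} J. Eggers and M. A. Fontelos, \emph{The role of self-similarity in singularities of partial differential equations}, Nonlinearity 22 (2009).
\bibitem{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 58 (1975).
\bibitem{LS18} J. Luk and J. Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity}, Invent. Math. 214 (2018).
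\bibitem{LS24} J. Luk and J. Speck, \emph{The stability of simple plane-symmetric shock formation for three-dimensional compressible Euler flow with vorticity and entropy}, Anal. PDE 17 (2024).
\bibitem{Ma} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.
\bibitem{NSV} I. Neal, S. Shkoller and V. Vicol, \emph{Gradient catastrophes and an infinite hierarchy of H\"older cusp-singularities for 1D Euler}, arXiv:2412.21040.
\bibitem{OP} S.-J. Oh and F. Pasqualotto, \emph{Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation}, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{SV} S. Shkoller and V. Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. 237 (2024).
\bibitem{Sp19} J. Speck, \emph{Multidimensional nonlinear geometric optics for transport operators with applications to stable shock formation}, Pure Appl. Anal. 1 (2019).
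\bibitem{We} J. C. Wells, \emph{Differentiable functions on Banach spaces with Lipschitz derivatives}, J. Differential Geometry 8 (1973).
\end{thebibliography}

\end{document}
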